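\documentclass[11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{defi*}{Definition}
\newtheorem*{cor*}{Corollary}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}

\newcommand{\lau}[1]{(\!(#1)\!)}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\dv}{div}

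\title{Transfer principles for the Kato--Kuzumaki conjecture\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Start with a finite or algebraically closed field of characteristic $p\geq 0$ and apply, in any order, extensions of finite transcendence degree and henselian valuations of finite rank, of equal or mixed characteristic. We prove that the resulting field satisfies Kato and Kuzumaki's property $C_i^q$ away from $p$ as soon as $i+q$ is at least the sum of the dimensions of the base field and of the steps. The $p$-primary part also holds if the field is perfect of characteristic $p$, or if characteristic zero is reached through a perfectoid field (provided that the dimension at that stage is positive). This settles the Kato--Kuzumaki conjecture away from $p$ for all function fields over all higher local fields, and in full for the perfections of those of positive characteristic.
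\end{abstract}

\tableofcontents

\section*{Introduction}

A field $k$ is $C_i$ if every form of degree $d$ in more than $d^i$ variables over $k$ has a non-trivial zero. Kato and Kuzumaki \cite{KK} proposed variants of this condition that should match the cohomological dimension. For a $k$-scheme $X$ of finite type, let $\Nm_q(X/k)$ be the subgroup of the Milnor group $\K_q(k)$ generated by the norms from the residue fields of the closed points of $X$. The field $k$ is $C_i^q$ if $\Nm_q(X/k')=\K_q(k')$ for every finite extension $k'/k$ and every hypersurface $X\subseteq\mathbf P^{N-1}_{k'}$ of degree $d$ with $N>d^i$. It is $C_i^q$ \emph{away from $p$} if the groups $\K_q(k')/\Nm_q(X/k')$, which have finite exponent, have no $\ell$-torsion for any prime $\ell\neq p$. The conjecture predicts that a field of dimension $n$ is $C_i^q$ exactly when $i+q\geq n$. It is false for general fields, and the problem is to decide it for the fields of arithmetic geometry.

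Wittenberg \cite{Wit} proved that $p$-adic fields are $C_1^1$, and Izquierdo \cite{Izq} proved the conjecture for complex function fields. Gambardella and Kartas \cite{GK} call a perfect field $k$ \emph{stably $C_i$} if all tame fields of equal characteristic with residue field $k$ and divisible value group are $C_i$. From transfer principles for this notion they deduce the conjecture for the perfections of $\F_p\lau{t_1}\cdots\lau{t_r}$ and of $k_0(x_1,\dots,x_m)\lau{t_1}\cdots\lau{t_r}$, where $k_0$ is algebraically closed.

Their method requires the valuations to have equal characteristic, and it does not allow a function field to be formed after a Laurent series field. For function fields over fields that are not algebraically closed, the literature contains partial results. The field $\F_p(x_1,\dots,x_m)$ is $C_m^1$ by Gambardella and Shaw \cite{GS}. Function fields of $p$-adic curves are $C_2^2$ by Izquierdo and Lucchini Arteche \cite{ILA}. Function fields of curves over $\Q_p\lau{t_2}\cdots\lau{t_r}$ are $C_{r+1}^{r+1}$ by Gambardella \cite{Gam}. The last two papers obtain better bounds under conditions on the points of the curve. In this article we remove both restrictions from the theorem of Gambardella and Kartas.

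\subsection*{Main results}

Recall that a field is PAC if every geometrically integral variety over it has a rational point.

\begin{defi*}
A \emph{tower} is a sequence of fields $F_0,F_1,\dots,F_m=F$ in which $F_0$ is algebraically closed (weight $0$), or finite or perfect PAC (weight $1$), and each further term $F_j$ is of one of two types.
\begin{itemize}
\item[(E)] $F_j$ is an extension of $F_{j-1}$. Its weight is the transcendence degree.
\item[(V)] $F_j$ is a henselian valued field of rank one, of any characteristic, with residue field $F_{j-1}$. Its weight is $\sup_\ell\dim_{\F_\ell}\Gamma/\ell\Gamma$, where $\Gamma$ is the value group.
\end{itemize}
The \emph{weight} $n$ of the tower is the sum of these weights, which we assume finite. We write $p\geq0$ for the characteristic of $F_0$.
\end{defi*}

\noindent A henselian valuation of finite rank is a succession of steps (V). Our first result lifts the $C_n$ property through a tower, one prime at a time. We denote by $F(\ell)$ a maximal prime-to-$\ell$ algebraic extension of $F$.

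\begin{thmalpha}\label{A}
Let $F$ be the last term of a tower of weight $n$. For every prime $\ell\neq p$, the field $F(\ell)$ is stably $C_n$.
\end{thmalpha}

\noindent The main point here is the case of mixed characteristic. Our second result gives the remaining properties.

\begin{thmalpha}\label{B}
Let $F$ be the last term of a tower of weight $n$, and let $i+q\geq n$. Then $F$ is $C_i^q$ away from $p$. It is $C_i^q$ in each of the following cases:
\begin{enumerate}
\item $p=0$;
\item $F$ is perfect of characteristic $p>0$ and $n\geq1$;
\item some step $F_j$ of type (V) has mixed characteristic and perfectoid completion, and $F_0,\dots,F_j$ has positive weight.
\end{enumerate}
\end{thmalpha}

\noindent For the most familiar towers the range $i+q\geq n$ is optimal.

\begin{cor*}
Assume that $F_0$ is finite or algebraically closed, that the steps (E) are finitely generated, and that the steps (V) are complete and discretely valued. Then $F$ is $C_i^q$ away from $p$ if and only if $i+q\geq n$. If $F$ has characteristic $p$, its perfection is $C_i^q$ if and only if $i+q\geq n$; if moreover $F_0$ is finite, $F$ itself is $C_1^{n-1}$.
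\end{cor*}

\noindent The corollary covers every finitely generated extension of every higher local field, for example $\Q_p\{\!\{t\}\!\}(x,y)$, as well as fields such as $\F_p\lau{t}(x)\lau{u}(y)$. It shows that $\F_p\lau t(x)$ is $C_1^2$. For an example of case (3), let $K$ be any untilt of the completed perfection of $\F_p\lau{t_1}\cdots\lau{t_r}$. Then $K(x_1,\dots,x_m)$ is $C_i^q$ whenever $i+q\geq r+m+1$.

Theorem~B of \cite{GK} assumes two ``stably uniform'' properties of the residue field, and a version for the usual properties is expected there. We prove such a version for henselian residue fields, with a single hypothesis.

\begin{thmalpha}\label{C}
Let $k$ be a field of characteristic zero with a non-trivial henselian valuation. If $k$ is $C_i^q$, then every henselian discretely valued field with residue field $k$ is $C_i^{q+1}$.
\end{thmalpha}

\noindent Two questions are not settled here. We do not prove the $p$-primary part of Theorem~\ref{B} outside the cases stated above, and we do not decide whether every $C_i$ field is stably $C_i$.

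\subsection*{Outline of proofs}

\subsubsection*{Proof sketch of Theorem \ref{A}}
In equal characteristic, the theory of a tame field is determined by its residue field and value group, so it suffices to examine one convenient field. This fails in mixed characteristic. For instance, on the Gauss extension of $\Q_p$ to $\Q_p(x)$ one can make the value group divisible by extracting roots of $p$ or roots of $p/x$. The first choice is accessible to the Lang--Nagata theorem, as in \cite{Kar}, but the second is not.

We therefore consider two first-order conditions on a valued field of characteristic $p$. One says that its untilts are $C_n$. The other is a $C_n$ condition for truncated Witt vectors, modelled on Lang's argument for $\Q_p^{\mathrm{ur}}$ \cite{Lang}. The second condition handles the roots of $p/x$, which correspond to a Gauss point of the Fargues--Fontaine curve, and the two conditions together pass through every step in characteristic $p$. General value groups are reached by decomposing an ultrapower, as in \cite{JK}.

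\subsubsection*{Proof sketch of Theorems \ref{B} and \ref{C}}
If $\Nm_q(X/F)\neq\K_q(F)$, some non-zero homomorphism $\psi\colon\K_q(F)\to\Z/\ell$ kills $\Nm_q(X/F)$. We construct an algebraic extension of $F$ on which $\psi$ survives and which has a tower of weight $n-q$. Theorem~\ref{A} then gives a contradiction. This is dual to the use of universal norms in \cite{Izq} and \cite{GK}, and it allows the extension to be chosen one finite step at a time.

The construction reduces to $q=1$ and to function fields of curves. Over a henselian field, a patching argument on the Berkovich curve, in the spirit of \cite{HHK} and \cite{Meh}, shows that $\psi$ survives in a henselization. Over a PAC field we use a local--global principle for the norms from two independent extensions, inspired by \cite{DW} and \cite{Izq}.

\subsection*{Organization of the paper}
\begin{itemize}
\item Section~\ref{prelim} recalls what we need about tame fields and Euler characteristics.
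\item Section~\ref{lift} proves Theorem~\ref{A}.
\item Section~\ref{char} studies characters of Milnor $\K$-theory, mainly for function fields of curves.
\item Section~\ref{appl} proves Theorem~\ref{B}, its corollary, and Theorem~\ref{C}.
\end{itemize}

\section{Preliminaries}\label{prelim}

A prime $\ell$ is fixed throughout. The henselization of $L$ at a valuation $w$ is written $L_w^h$. For norms in Milnor $\K$-theory we use the projection and base change formulas of \cite[\S7.3]{GSz}. The Lang--Nagata theorem \cite{Lang,Nag} says that an extension of transcendence degree $m$ of a $C_n$ field is $C_{n+m}$.

\subsection{Tame fields}

A henselian field is \emph{tame} if it is defectless, its residue field is perfect, and its value group is divisible by the residue characteristic when this is positive.

\begin{fact}[{\cite[Theorem 1.4, Lemma 3.7]{Kuh}}]\label{kuh}\leavevmode
\begin{enumerate}
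\item Tame fields of equal characteristic with elementarily equivalent residue fields and value groups are elementarily equivalent as valued fields.
\item In any characteristic, an immediate extension of tame fields is elementary.
\item Let $K'$ be relatively algebraically closed in a tame field $K$. If the residue field extension is algebraic, then $K'$ is tame and has the same residue field as $K$.
\end{enumerate}
\end{fact}

\noindent Following \cite{Wit}, a field is \emph{strongly $C_1^0$} if, for every proper scheme $X$ over a finite extension and every coherent sheaf $\mathcal F$ on $X$, the Euler characteristic $\chi(X,\mathcal F)$ is the degree of a zero-cycle on $X$.

\begin{fact}[{\cite[Theorems A and C, Proposition 1.16]{GK}}]\label{gk}\leavevmode
\begin{enumerate}
\item A perfect extension of transcendence degree $m$ of a stably $C_n$ field is stably $C_{n+m}$.
\item A $C_n$ field is stably $C_n$ if it has a non-trivial tame valuation, or if it has characteristic zero and a non-trivial henselian valuation.
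\item A tame field with divisible value group and strongly $C_1^0$ residue field is strongly $C_1^0$.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Theorem 5.9]{Kuh}, \cite[Corollary 1.2.2]{MB}}]\label{approx}
Let $(K,v)$ be a perfect henselian field of rank one. Then $K$ is existentially closed in its completion. A form $f$ of degree $d$ over $K$ has a non-trivial zero as soon as $v(f(z))-d\min_jv(z_j)$ is unbounded above on $K^N\setminus\{0\}$.
\end{fact}

\noindent A non-zero densely ordered abelian group is \emph{regularly dense} if, for every $m\geq 1$, every non-empty open interval contains a multiple of $m$. Dense subgroups of $\R$ are examples. The property passes to ultrapowers and to non-zero convex subgroups.

\begin{fact}[\cite{RZ}]\label{rz}
Two regularly dense groups $\Gamma$, $\Gamma'$ with $|\Gamma/m\Gamma|=|\Gamma'/m\Gamma'|<\infty$ for all primes $m$ are elementarily equivalent.
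\end{fact}

\subsection{Special fields}

We call a field \emph{special} if its characteristic is not $\ell$ and all its finite extensions have $\ell$-power degree. Thus $F(\ell)$ is special when $\operatorname{char}F\neq\ell$. Special fields are perfect. Their algebraic extensions, relatively algebraically closed subfields and ultrapowers are special. A special henselian field of residue characteristic different from $\ell$ is tame, its residue field is special, and its value group is a $\Z_{(\ell)}$-module. Conversely, the Hahn field $k\lau{u^\Gamma}$ is special if $k$ is special and $\Gamma$ is a $\Z_{(\ell)}$-module. A special algebraic extension of a finite or PAC field is PAC \cite[\S11.2]{FJ}.

Put $\rho(\Gamma)=\dim_{\F_\ell}\Gamma/\ell\Gamma$. For a valued field $K$ with value group $\Gamma$ we also write $\rho(K)$.

\begin{lemma}\label{rho}
Let $\Gamma\subseteq\Gamma'$ be torsion-free abelian groups such that $\rho(\Gamma)$ is finite and $A=\Gamma'/\Gamma$ is torsion. Then $\rho(\Gamma')\leq\rho(\Gamma)$, with strict inequality if the $\ell$-primary part of $A$ is infinite.
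\end{lemma}
\begin{proof}
The sequence $0\to A[\ell]\to\Gamma/\ell\to\Gamma'/\ell\to A/\ell\to0$ is exact. So the $\ell$-primary part of $A$ is the sum of a finite group and $(\Q_\ell/\Z_\ell)^c$, and $\rho(\Gamma')=\rho(\Gamma)-c$.
\end{proof}

\begin{lemma}\label{model}
Let $K$ be a special henselian field of rank one and equal characteristic, with residue field $k$ and $1\leq\rho(K)=r<\infty$. Then $K$ is elementarily equivalent to a special extension of $k$ of transcendence degree $r$.
\end{lemma}
\begin{proof}
Choose $\Q$-linearly independent real numbers $\gamma_1,\dots,\gamma_r$ and put $\Delta=\bigoplus\Z_{(\ell)}\gamma_j$. The algebraic closure of $k(u^{\gamma_1},\dots,u^{\gamma_r})$ in $k\lau{u^\Delta}$ is special and henselian, with residue field $k$ and value group $\Delta$. Apply Facts~\ref{rz} and \ref{kuh}(1).
\end{proof}

\noindent The next lemma uses the d\'evissage of coherent sheaves from \cite{ELW} and \cite{Wit}.

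\begin{lemma}\label{euler}\leavevmode
\begin{enumerate}
\item A perfect PAC field is strongly $C_1^0$.
\item Let $X$ be proper over a perfect field of characteristic $p>0$ and let $\mathcal F$ be coherent on $X$. Then $X$ has a zero-cycle of degree $m\chi(X,\mathcal F)$ with $p\nmid m$.
\item Let $k$ be special and strongly $C_1^0$, and let $D_\ell$ be the $\ell$-part of an integer $D\geq 1$. Any $S$ forms of degree $D$ in $N>SD_\ell$ variables over $k$ have a common non-trivial zero. In particular $k$ is $C_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The Grothendieck group $G_0(X)$ is generated by the direct images of the sheaves $\Oo_Z$, where $Z$ is the normalization of an integral closed subscheme. Such a $Z$ is geometrically integral over the PAC field $k'=H^0(Z,\Oo_Z)$. So it has a $k'$-point, and the degree of $k'$ divides $\chi(Z,\Oo_Z)$.

(2) Let $\Phi$ be the absolute Frobenius of $X$. The map $\Phi_*$ preserves Euler characteristics. It acts as $p^j$ on the $j$-th graded piece of the filtration of $G_0(X)$ by dimension of support. Hence $\prod_{j=1}^{\dim X}(\Phi_*-p^j)[\mathcal F]$ is the class of a zero-cycle of degree $\prod_j(1-p^j)\cdot\chi(X,\mathcal F)$.

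(3) Suppose that the zero scheme has no $k$-point. Then $\ell$ divides the Euler characteristic of every coherent sheaf on it, hence that of every twist of the Koszul complex of the forms. For large twists these numbers are the coefficients of $(1-T^D)^S/(1-T)^N$. This series is therefore a polynomial modulo $\ell$. Since $1-T^D$ vanishes to order $D_\ell$ at $T=1$ over $\F_\ell$, we get $N\leq SD_\ell$.
\end{proof}

\subsection{Towers at a fixed prime}

\begin{defi}
An \emph{$\ell$-tower} is defined as a tower, with two changes. A step (V) has weight $\rho(F_j)$. The field $F_0$ has characteristic different from $\ell$, and it may also be a henselian field of rank one and mixed characteristic $(0,\ell)$ with perfectoid completion. We call the latter a \emph{perfectoid base} and give it weight $1$.
\end{defi}

\noindent No field in an $\ell$-tower has characteristic $\ell$. Algebraic extensions of a perfectoid base are again perfectoid bases \cite[Theorem 3.7]{Sch}.

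\section{Lifting the \texorpdfstring{$C_n$}{Cn} property in arbitrary characteristic}\label{lift}

Until \S\ref{proofA}, $p$ is a prime different from $\ell$.

\subsection{Absolutely \texorpdfstring{$C_n$}{Cn} fields}

Let $(P,v)$ be a perfect, non-trivially valued field of characteristic $p$, with valuation ring $\Oo_P$ and maximal ideal $\mm_P$. Put $W_M(P)=W(\Oo_P)/p^M$. Every element of this ring is uniquely a sum $\sum_{j<M}[z_j]p^j$, and we call the $z_j\in\Oo_P$ its \emph{digits}. It lies in the ideal $([e],p^a)$ if and only if its first $a$ digits are divisible by $e$. We consider two conditions on $P$.

\begin{itemize}
\item[$(\mathrm W_n)$] Let $1\leq a\leq M$ and $Na>Rd^nM$. Let $e\in\mm_P$ and $h\in\Oo_P$ be non-zero. For all forms $f_1,\dots,f_R$ of degree $d$ in $N$ variables over $W_M(P)$, there is $z\in W_M(P)^N$ such that every $f_i(z)$ is divisible by $[h]$ and some coordinate of $z$ is not in $([e],p^a)$.
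\item[$(\mathrm U_n)$] Let $M\geq1$, $N>d^n$ and $0\neq s\in\mm_P$. Every form of degree $d$ in $N$ variables over $W_M(P)/(p-[s])$ has a zero with an invertible coordinate.
\end{itemize}

\noindent Each condition is a set of first-order sentences in the language of valued fields, and each passes to directed unions.

Suppose that $P$ is complete of rank one. Then $W(\Oo_P)/(p-[s])$ is the valuation ring of a perfectoid field $P_s^\sharp$ of characteristic zero with tilt $P$. It has the same residue field, value group and absolute Galois group as $P$. Every perfectoid field of characteristic zero that contains a compatible system of $p$-power roots of $p$ arises in this way \cite[\S3]{Sch}, \cite[\S3.5]{KL}. By Fact~\ref{approx}, $(\mathrm U_n)$ holds if and only if all the fields $P_s^\sharp$ are $C_n$.

\begin{defi}
A special field $k$ of characteristic $p$ is \emph{absolutely $C_n$} if every finite extension of $k\lau{u^\Q}$ satisfies $(\mathrm W_n)$ and $(\mathrm U_n)$.
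\end{defi}

\noindent Finite extensions of a given degree of a henselian field are uniformly interpretable in it. So by Fact~\ref{kuh}(1) this property depends only on the theory of $k$. For the same reason, $k\lau{u^\Q}$ may be replaced by any special henselian field of characteristic $p$ with residue field $k$ and non-zero divisible value group. Taking directed unions, we see that algebraic extensions of absolutely $C_n$ fields are absolutely $C_n$. The case $R=a=M=1$ of $(\mathrm W_n)$ and Fact~\ref{approx} show that $k\lau{u^\Q}$ is $C_n$. Hence an absolutely $C_n$ field is stably $C_n$.

\begin{prop}\label{base}
An algebraically closed field of characteristic $p$ is absolutely $C_0$. A special PAC field of characteristic $p$ is absolutely $C_1$.
\end{prop}
\begin{proof}
Let $k$ be the field, let $n\in\{0,1\}$ be the corresponding index, and let $P$ be finite over $k\lau{u^\Q}$. The fields $P$ and $P_s^\sharp$ are special and tame, with divisible value group. If $n=0$ they are algebraically closed. If $n=1$ they are strongly $C_1^0$, by Lemma~\ref{euler}(1) and Fact~\ref{gk}(3). Lemma~\ref{euler}(3) now gives $(\mathrm U_n)$.

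For $(\mathrm W_n)$, take for $z$ a vector whose first $a$ digits are $Na$ unknowns $\xi$ and whose other digits vanish. The $RM$ digits of the $f_i(z)$ are homogeneous of degree $d$ in $\Oo_P[\xi^{1/p^\infty}]$. For large $c$ they are thus forms of degree $dp^c$ in the $\xi^{1/p^c}$. The $\ell$-part of $dp^c$ is at most $d$. So these forms have a common non-trivial zero, by Lemma~\ref{euler}(3) if $n=1$ and because $Na>RM$ if $n=0$. Scale this zero so that its coordinates are integral and one of them is a unit.
\end{proof}

\subsection{Transition theorems}

\begin{lemma}\label{WLN}
Let $P$ have rank one and divisible value group, and let it satisfy $(\mathrm W_n)$.
\begin{enumerate}
\item The perfection of $P(t_1,\dots,t_m)$, with the Gauss valuation, satisfies $(\mathrm W_{n+m})$.
\item Every algebraic valued extension $P'/P$ satisfies $(\mathrm W_n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
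The conclusion becomes stronger when $v(e)$ decreases and $v(h)$ increases. So we may assume that $e,h\in P$ and that $e$ divides $h$.

(1) The Gauss valuation ring is a localization of $A=\Oo_P[t_1^{1/p^\infty},\dots,t_m^{1/p^\infty}]$, and $W(A)/p^M=W_M(P)[[t_1]^{1/p^\infty},\dots,[t_m]^{1/p^\infty}]$. After multiplying the $f_i$ by the Teichm\"uller lift of a unit, we may assume that their coefficients are polynomials over $W_M(P)$ of degree at most $D$ in $T_j=[t_j]^{1/p^c}$, for some $c$ and $D$. Take for the coordinates of $z$ unknown polynomials of degree less than $b$ in each $T_j$. The coefficients of the $f_i(z)$ are at most $R(db+D)^m$ forms of degree $d$ in $Nb^m$ variables. If $Na>Rd^{n+m}M$, then $(\mathrm W_n)$ applies to them for large $b$. It yields $z$ such that $[h]$ divides every $f_i(z)$ and some coordinate of $z$ is not in the ideal $([e],p^a)$ of $W(A)/p^M$. One of the first $a$ digits of that coordinate is not in $eA$, so its Gauss valuation is less than $v(e)$.

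(2) The ring $W_M(P)/[h]$ does not change under completion. We may therefore assume that $P'/P$ is a finite extension of complete fields. Choose a basis $\omega_1,\dots,\omega_c\in\Oo_{P'}$ and $0\neq\eta\in\Oo_P$ with $\eta\Oo_{P'}\subseteq\bigoplus\Oo_P\omega_j$. Replacing $\eta$ and the $\omega_j$ by their roots of a large $p$-power order, we arrange that $Mv(\eta)<v(e)$. By induction on $M$, the $[\omega_j]$ are linearly independent over $W_M(P)$ and their span contains $[\eta]^MW_M(P')$.

Write $z=\sum_jz^{(j)}[\omega_j]$ with $z^{(j)}\in W_M(P)^N$. Then $[\eta]^Mf_i(z)=\sum_jf_{ij}[\omega_j]$, where the $f_{ij}$ are $Rc$ forms of degree $d$ in $Nc$ variables over $W_M(P)$. Apply $(\mathrm W_n)$ to them, with $e/\eta^M$ and $h\eta^M$ in place of $e$ and $h$. Since $[\eta]$ is not a zero divisor, $[h]$ divides every $f_i(z)$. If all coordinates of $z$ were in $([e],p^a)$, then those of all $[\eta]^Mz^{(j)}$ would be in the ideal $([e],p^a)$ of $W_M(P)$. Those of all $z^{(j)}$ would then be in $([e/\eta^M],p^a)$, which is not the case.
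\end{proof}

\begin{prop}\label{trdeg}
If $k$ is absolutely $C_n$, then every special extension $k_1/k$ of transcendence degree $m$ is absolutely $C_{n+m}$.
\end{prop}
\begin{proof}
Finite extensions of $k_1$ satisfy the same hypothesis, so it suffices to check the two conditions for $P_1=k_1\lau{u^\Q}$. We may assume that $k$ is algebraically closed in $k_1$.

\medskip\noindent\textbf{Step 1:} the condition $(\mathrm W_{n+m})$. Let $t_1,\dots,t_m$ be a transcendence basis of $k_1/k$. The algebraic closure of $k\lau{u^\Q}(t_1,\dots,t_m)$ in $P_1$ satisfies $(\mathrm W_{n+m})$ by Lemma~\ref{WLN}. It is elementarily equivalent to $P_1$ by Fact~\ref{kuh}.

\medskip\noindent\textbf{Step 2:} the condition $(\mathrm U_{n+m})$. Let $0\neq s\in\mm_{P_1}$ and $K=(P_1)^\sharp_s$. It suffices to find a $C_{n+m}$ subfield of $K$ with value group $\Q$, over whose residue field $k_1$ is algebraic. Indeed, its algebraic closure in $K$ is then $C_{n+m}$, and is an elementary subfield of $K$ by Fact~\ref{kuh}(2) and (3).

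Let $c\in k_1^\times$ be the leading coefficient of $s$. Put $s'=s$ if $c\in k$, and $s'=s/c$ otherwise. Let $P\subseteq P_1$ be the completion of the algebraic closure of $k(s')$ in $P_1$. A series with leading coefficient $1$ has roots of every order in $P_1$. Hence $P$ is special, with residue field $k$ and value group $\Q$. It therefore satisfies $(\mathrm W_n)$ and $(\mathrm U_n)$.

If $c\in k$, then $P_s^\sharp\subseteq K$ is $C_n$. We conclude by adjoining lifts of $t_1,\dots,t_m$ to it.

Suppose that $c\notin k$, so that $c$ is transcendental over $k$. Let $\theta\colon W(\Oo_P)\to\Oo_K$ be the natural map. The element $p/\theta([s'])$ is a unit with residue $c$. Terms of equal valuation in the following sum therefore cannot cancel:
\begin{equation}\label{gauss}
v\Bigl(\theta\Bigl(\sum_j[z_j]p^j\Bigr)\Bigr)=\min_j\,\bigl(v(z_j)+jv(p)\bigr).
\end{equation}
Let $B\subseteq K$ be the closure of the fraction field of $\theta(W(\Oo_P))$. We claim that $B$ is $C_{n+1}$.

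Let $f$ be a form of degree $d$ in $N>d^{n+1}$ variables over $W(\Oo_P)$, and let $b\geq1$. Put $M=da+b$, with $a$ so large that $Na>d^nM$. Apply $(\mathrm W_n)$ with $e=s'$ and $h=s'^M$, and lift the solution to $z\in W(\Oo_P)^N$. Then $v(\theta(f(z)))\geq Mv(p)$. By \eqref{gauss}, some coordinate of $\theta(z)$ has valuation less than $av(p)$. After scaling $\theta(z)$, we get a primitive vector at which $\theta(f)$ has valuation at least $bv(p)$. By scaling and density, every form of degree $d$ in $N$ variables over $B$ takes values of arbitrarily large valuation on primitive vectors. Fact~\ref{approx} proves the claim.

The residue field of $B$ contains $k(c)$. We conclude by adjoining to $B$ lifts of a transcendence basis of $k_1/k(c)$, which has $m-1$ elements.
\end{proof}

\begin{prop}\label{val}
Let $K$ be a special henselian field of rank one and characteristic $p$, with $\rho(K)=r<\infty$. If its residue field $k$ is absolutely $C_n$, then $K$ is absolutely $C_{n+r}$.
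\end{prop}
\begin{proof}
For $r\geq1$, combine Lemma~\ref{model} and Proposition~\ref{trdeg}. Let $r=0$, so that the value group of $K$ is divisible. Let $P$ be finite over $K\lau{u^\Q}$, let $w$ be its $u$-adic valuation, and let $v$ be the composite of $w$ with the valuation of the residue field. Then $(P,v)$ has divisible value group and residue field finite over $k$, so it satisfies both conditions.

The ring $\Oo_w$ is a localization of $\Oo_v$, and $\mm_w\subseteq\mm_v$. Any data for $(P,w)$ become data for $(P,v)$ after multiplying $h$ and the forms by a $w$-unit and its Teichm\"uller lift. Condition $(\mathrm U_n)$ for $w$ follows at once. For $(\mathrm W_n)$, apply the condition for $v$ with some $e\in\mm_v\setminus\mm_w$. One of the first $a$ digits of a coordinate of the solution is then a $w$-unit.
\end{proof}

\subsection{Proof of Theorem \ref{A}}\label{proofA}

We prove the following statement, which also allows a perfectoid base.

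\begin{thm}\label{Aell}
If $F$ is the last term of an $\ell$-tower of weight $n$, then every special algebraic extension $E$ of $F$ is stably $C_n$. In positive characteristic, $E$ is absolutely $C_n$.
\end{thm}
\begin{proof}
We use twice the following construction. Let $E$ be a henselian field of mixed characteristic with residue field $k$ and dense value group $\Gamma\subseteq\R$. Let $E^*$ be a non-principal ultrapower indexed by $\mathbf N$. Let $\Delta_0\subset\Delta_1\subset\Gamma^*$ be the subgroups of infinitesimal and of bounded elements. The valuation of $E^*$ decomposes into henselian places
\begin{equation}\label{dec}
E^*\longrightarrow E_1\longrightarrow E_0\longrightarrow k^*
\end{equation}
with value groups $\Gamma^*/\Delta_1$, $\Delta_1/\Delta_0=\R$ and $\Delta_0$. The middle place has mixed characteristic. Since $\Gamma$ is dense, $\Gamma^*/\Delta_0$ is divisible. In particular $\Delta_0/m\Delta_0\simeq\Gamma^*/m\Gamma^*$ for all $m\geq1$.

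We now argue by induction on the length of the tower.

\medskip\noindent\textbf{The base.} In positive characteristic this is Proposition~\ref{base}. In characteristic zero, the algebraically closed case is clear, and the PAC case follows from Lemma~\ref{euler} and Fact~\ref{gk}(3).

For a perfectoid base, use \eqref{dec}. The field $E_0$ is perfect of characteristic $\ell$, since Frobenius is surjective on $\Oo_E/\ell$. Its Galois group is pro-$\ell$, so it is strongly $C_1^0$ by Lemma~\ref{euler}(2). By $\aleph_1$-saturation, $E_1$ is spherically complete, hence defectless, hence tame. Applying Fact~\ref{gk}(3) twice shows that $E^*$ is strongly $C_1^0$. So $E^*$ and $E$ are $C_1$, and Fact~\ref{gk}(2) concludes.

\medskip\noindent\textbf{A step (E).} The algebraic closure in $E$ of the preceding field is special. Apply Proposition~\ref{trdeg} or Fact~\ref{gk}(1), according to the characteristic.

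\medskip\noindent\textbf{A step (V) of weight $r$.} We have $\rho(E)\leq r$ by Lemma~\ref{rho}, and the induction hypothesis applies, with $n-r$, to the residue field $k$ of $E$. In positive characteristic, use Proposition~\ref{val}. In characteristic zero it suffices, by Fact~\ref{gk}(2), to show that $E$ is $C_n$. If $k$ has characteristic zero, this follows from the definition of stably $C_{n-r}$ when $\rho(E)=0$, and from Lemma~\ref{model} and Lang--Nagata otherwise.

Let $E$ have mixed characteristic $(0,p)$. As $p\neq\ell$, every element of $E$ is a $p$-th power. So the completion of $E$ is of the form $P_s^\sharp$. If $\rho(E)=0$, then $P$ satisfies $(\mathrm U_{n-r})$, and $E$ is $C_{n-r}$ by Fact~\ref{approx}. This argument applies to any special henselian field of rank one and mixed characteristic with divisible value group and absolutely $C_j$ residue field, and shows that it is $C_j$.

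In general, use \eqref{dec}. By Facts~\ref{rz} and \ref{kuh}(1), $E_0$ is elementarily equivalent to $k\lau{u^\Gamma}$. It is therefore absolutely $C_n$, by Proposition~\ref{val}. By the case just treated, $E_1$ is $C_n$, and it is stably $C_n$ by Fact~\ref{gk}(2). Hence $E^*$ is $C_n$, and so is $E$.
\end{proof}

\section{Characters of Milnor \texorpdfstring{$\K$}{K}-theory}\label{char}

In this section the given fields are countable and of characteristic different from $\ell$.

\subsection{Basic properties}

\begin{defi}
A \emph{character of degree $q$} of $F$ is a non-zero homomorphism $\psi\colon\K_q(F)\to\Z/\ell$. If no degree is mentioned, it is $1$. For a finite extension $L/F$ put $\psi_L=\psi\circ\Nm_{L/F}$. An algebraic extension $E/F$ is a \emph{carrier} of $\psi$ if $\psi_L\neq0$ for every finite subextension $L$.
\end{defi}

\noindent Subextensions and directed unions of carriers are carriers. Since the complement of a proper subgroup generates the group, a character is non-zero somewhere on any such complement.

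\begin{lemma}\label{formal}
Let $\psi$ be a character of $F$, of any degree in (1) and of degree one in (2)--(4).
\begin{enumerate}
\item If $E$ is a carrier, so is $E(\ell)$. If $F\subseteq F'\subseteq F(\ell)$, then $\psi$ extends to a character of $F'$ all of whose carriers carry $\psi$.
\item Let $F_0\subseteq F$ be a subfield with $\psi|_{F_0^\times}\neq0$, and let $E_0/F_0$ carry this restriction. Then some compositum $E_0F$ carries $\psi$.
\item If $\psi(g)\neq0$, some field generated over $F$ by a compatible system of $\ell$-power roots of $-g$ carries $\psi$.
\item If $F(\ell)$ is $C_1$, the algebraic closure of $F$ carries $\psi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A finite extension of $E$ of degree prime to $\ell$ descends to an extension $L'/L$ of the same degree, for all large finite $L\subseteq E$. The restriction of $\psi_{L'}$ to $\K_q(L)$ is $[L':L]\psi_L\neq0$. For the second claim, use $[L:F]^{-1}\psi_L$ on $\K_q(L)$ for each finite $L\subseteq F'$, and descend finite extensions of $F'$ in the same way.

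(2) and (3) Let $A_1\subseteq A_2\subseteq\cdots$ be finite $F$-algebras such that $\psi\circ\Nm_{A_j/F}$ is non-zero on each $A_j^\times$. The norm from $A_j$ is a product of powers of the norms from its residue fields. So the primes of $A_j$ whose residue field is a carrier form a non-empty finite set. These sets form an inverse system, and therefore some residue field of $\bigcup A_j$ is a carrier. For (2), take $A_j=L_j\otimes_{F_0}F$, where the $L_j$ exhaust $E_0$. For (3), take $A_j=F[T]/(T^{\ell^j}+g)$, in which $-T$ has norm $g$.

(4) Norms of finite extensions of a $C_1$ field are surjective. Now use (1).
\end{proof}

\begin{lemma}\label{local}
Let $T$ be a finite set of inequivalent rank one valuations on $L$. Let $\psi$ be a character of $L$ that kills every element which is an $\ell$-th power in $L_w^h$ for all $w\in T$. Then, for some $w\in T$, there is a character of $L_w^h$ all of whose carriers carry $\psi$.
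\end{lemma}
\begin{proof}
The $\ell$-th powers are open in $(L_w^h)^\times$. By weak approximation, $L^\times$ surjects onto $\prod_{w\in T}(L_w^h)^\times/\ell$. So $\psi=\sum_w\psi_w$, with $\psi_w$ defined on $(L_w^h)^\times$. Choose $w$ with $\psi_w\neq0$. Let $M$ be a finite carrier of $\psi_w$, and let $b_0\in M^\times$ satisfy $\psi_w(\Nm b_0)\neq0$. For every sufficiently large finite subextension $L'/L$ of $M$, the field $M$ is the henselization of $L'$ at a valuation $w'$. Choose $b\in L'$ close to $b_0$ at $w'$ and close to $1$ at the other valuations above $T$. Then $\psi_{L'}(b)\neq0$.
\end{proof}

\subsection{Curves over henselian fields}

Let $(K,v)$ be a perfect henselian field of rank one, with completion $\widehat K$. Let $F/K$ be a function field in one variable, and let $\psi$ be a character of $F$.

For a finite extension $L/F$, with smooth projective curve $Y$, let $\Omega(L)$ be the Berkovich space of $Y_{\widehat K}$. Its points are the real valuations of $L$ extending $v$, together with the closed points of $Y$, which we view as discrete valuations trivial on $K$. It is a compact Hausdorff space of dimension one, so sheaves on it have no $H^2$ \cite[Proposition 1.2.18]{Ber93}.

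Let $\Mm$ be the sheaf of meromorphic functions on $\Omega(L)$. Its stalks are fields. The local rings of $\Omega(L)$ and their residue fields are henselian \cite[Theorems 2.1.5 and 2.3.3]{Ber93}, and so the separable closure of $L$ in $\Mm_w$ is $L_w^h$. In particular, a finite extension of $L$ embeds in $L_w^h$ for an open set of $w$. Therefore
\[
S(L)=\{w\in\Omega(L): L_w^h\text{ carries }\psi\}
\]
is closed. For $L\subseteq L'$, restriction maps $S(L')$ into $S(L)$.

\begin{prop}\label{patch}
Suppose that $S(L)$ is contained in a finite set $T\subseteq\Omega(L)$. If $g\in L^\times$ is an $\ell$-th power in $L_w^h$ for every $w\in T$, then $\psi_L(g)=0$.
\end{prop}
\begin{proof}
For an \'etale $L$-algebra $A$, put $\Gg_A=(A\otimes_L\Mm)^\times$. This is the direct image of the sheaf $\Mm^\times$ of a smooth projective analytic curve $Y'$. On $Y'$ there is an exact sequence $1\to\Oo^\times\to\Mm^\times\to\mathcal D\to0$, where $\mathcal D$ is a direct sum of skyscraper sheaves. Since $Y'$ is compact, $H^1(Y',\mathcal D)=0$. By GAGA \cite[\S\S3.4, 3.6]{Ber90}, every line bundle on $Y'$ comes from a divisor and every meromorphic function is rational. Hence $H^1(Y',\Mm^\times)=0$, and the Leray spectral sequence gives
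\begin{equation}\label{gaga}
H^0(\Omega(L),\Gg_A)=(A\otimes_LL\widehat K)^\times,\qquad H^1(\Omega(L),\Gg_A)=0.
\end{equation}

On some open neighbourhood $U$ of $T$ we have $g=\gamma^\ell$ with $\gamma\in\Mm^\times(U)$. By compactness there are finite separable extensions $L_1,\dots,L_r$ of $L$ with $\psi_{L_j}=0$ such that the open set $V$ of those $w$ for which some $L_j$ embeds in $\Mm_w$ contains $\Omega(L)\setminus U$. Put $B=\prod L_j$. Let $\Nm$ be the norm from $B$ to $L$, and let $\Nm_1,\Nm_2$ be the norms from $B\otimes_LB$ to its two factors. Consider the complex
\[
\Gg_{B\otimes B}\times\Gg_B\xrightarrow{\ \partial\ }\Gg_B\times\Gg_L\xrightarrow{\ \nu\ }\Gg_L\longrightarrow1,
\]
\[
\partial(x,y)=\bigl(\Nm_1(x)\Nm_2(x)^{-1}y^\ell,\ \Nm(y)^{-1}\bigr),\qquad\nu(b,c)=\Nm(b)c^\ell.
\]
It is exact at every $w\in V$. Indeed, there $B\otimes\Mm_w=\Mm_w\times B'$, so $\Nm$ is surjective. Modulo the image of $\partial$, an element of $\ker\nu$ is thus of the form $(b,1)$ with $\Nm(b)=1$. Decompose $B\otimes B\otimes\Mm_w$ along the second factor as $(B\otimes\Mm_w)\times(B\otimes B')$. The element $x=(b,1)$ has $\Nm_1(x)=b$ and $\Nm_2(x)=1$, as required.

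So $\nu\colon\operatorname{coker}\partial\to\Gg_L$ is an isomorphism over $V$. The section $\nu^{-1}(g)$ on $V$ and the class of $(1,\gamma)$ on $U$ glue to a global section of $\operatorname{coker}\partial$. By \eqref{gaga} and the vanishing of $H^2(\Omega(L),\ker\partial)$, we have $H^1(\Omega(L),\operatorname{im}\partial)=0$. The section therefore lifts to $\Gg_B\times\Gg_L$, and the equation $g=\Nm(b)c^\ell$ has a solution over $L\widehat K$. After clearing denominators, this solution is a $\widehat K$-point of a finite system of equations and inequations over $K$. By Fact~\ref{approx} there is a solution with $b\in B^\times$ and $c\in L^\times$. Hence $\psi_L(g)=0$.
\end{proof}

\begin{cor}\label{hens}
Every carrier $E$ of $\psi$ has a valuation $w$, lying above a point of $\Omega(F)$, such that $E_w^h$ is a carrier.
\end{cor}
\begin{proof}
For finite $L\subseteq E$, the compact set $S(L)$ is non-empty by Proposition~\ref{patch} with $T=\emptyset$. Take $w\in\varprojlim S(L)$.
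\end{proof}

\noindent Call $w\in\Omega(L)$ \emph{residual} if it extends $v$ and its residue field extension is transcendental. Such a $w$ extends the Gauss valuation of $K(x)$ for some $x\in L$, so there are only countably many residual points. By Abhyankar's inequality, their value groups are torsion over $vK$.

\begin{prop}\label{tri}
At least one of the following holds.
\begin{itemize}
\item[(a)] The algebraic closure of $F$ carries $\psi$.
\item[(b)] There are a finite extension $L/F$, a residual $w\in\Omega(L)$, and a character of $L_w^h$ all of whose carriers carry $\psi$.
\item[(c)] There is a henselian carrier $(E,w)$ such that $w|_F\in\Omega(F)$ is not residual and $\rho(wE)\leq\rho(wK)$.
\end{itemize}
\end{prop}
\begin{proof}
Assume that (a) and (b) fail. By Lemma~\ref{formal}(1), $\psi_M=0$ for some finite Galois extension $M/F$. Let $L$ be a finite carrier. We describe two ways of enlarging it.

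\medskip\noindent\textbf{Step 1:} for a residual $w_0\in\Omega(F)$, there is a finite carrier $L'\supseteq L$ such that $S(L')$ has no point above $w_0$.

Let $T\subseteq\Omega(L)$ be the fibre over $w_0$. Since (b) fails, Proposition~\ref{patch} and Lemma~\ref{local} give $w\in S(L)\setminus T$. By weak approximation, choose a monic polynomial over $L$ that is close at the points of $T$ to the minimal polynomial of a generator of $ML/L$, and close at $w$ to a split separable polynomial. Let $L'$ be generated by one of its roots in $L_w^h$. This is a carrier. By Krasner's lemma, each henselization of $L'$ above $T$ contains $M$, and so is not a carrier.

\medskip\noindent\textbf{Step 2:} for a non-constant $z\in F$, there is a finite carrier $L'\supseteq L$ such that $\ell$ divides $(wL':wL)$ for every $w\in\Omega(L')$ with $w(z)\notin\Q\cdot wK$.

For such a $w$, the group $wL/wK$ is finitely generated of rank one. Let $\sigma\colon L^\times\to\Z$ be the induced map onto its quotient by torsion. If $\sigma(y)\neq0$, then $wK(y)=wK\oplus\Z w(y)$. The fundamental inequality thus gives $|\sigma(y)|\leq[L:K(y)]$ for every non-constant $y\in L$. Choose a non-constant $g_0$ with $\psi_L(g_0)\neq0$. Put $g=g_0z^{\ell N}$ with $\ell N>[L:K(g_0)]$. For all $w$ under consideration, $0<|\sigma(g)|\leq[L:K(g)]$. Choose $c$ with $\ell^c>[L:K(g)]$. By Lemma~\ref{formal}(3), some $L'=L((-g)^{1/\ell^c})$ is a carrier, and it has the required property.

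\medskip\noindent\textbf{Step 3.} Build an increasing sequence of finite carriers by applying Step~1 to every residual point of $\Omega(F)$, and Step~2 infinitely often to every non-constant $z\in F$. Apply Corollary~\ref{hens} to the union. We get a henselian carrier $(E,w)$ with $w|_F$ not residual. If $wF/wK$ is torsion, Lemma~\ref{rho} gives (c). Otherwise $\rho(wF)\leq\rho(wK)+1$, and the $\ell$-primary part of $wE/wF$ is infinite by Step~2. Again Lemma~\ref{rho} gives (c).
\end{proof}

\noindent When the residue characteristic is $\ell$ we use the following variant.

\begin{prop}\label{perfd}
Suppose that $K$ is a perfectoid base. Then $\psi$ has a henselian carrier $(E,w)$ which is either a perfectoid base, or has $\ell$-divisible value group and residue field algebraic over $K$.
\end{prop}
\begin{proof}
Write $|\cdot|_w$ for the seminorm of a point $w$; at a closed point of the curve it is given by evaluation. Let $L$ be a finite carrier and $y\in L^\times$. We claim that there is a finite carrier $L'\supseteq L$ such that, for every $w\in\Omega(L')$, some $z\in L'^\times$ satisfies
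\begin{equation}\label{near}
|y/z^\ell-1|_w<|\ell|^{1/2}.
\end{equation}
Choose a non-constant $g$ with $\psi_L(g)\neq0$. Multiplying it by an $\ell$-th power, we arrange that it vanishes at all zeros and poles of $y$. Let $L_\infty$ be a carrier generated by compatible $\ell$-power roots of $-g$, and let $w$ be a point of $\Omega(L_\infty)=\varprojlim\Omega(L')$, the limit over finite subextensions.

If $w$ extends $v$, the completion of $K((-g)^{1/\ell^\infty})$ is a completed residue field of the perfectoid affine line, hence perfectoid \cite[Corollary 6.7]{Sch}. The completion of its finite extension $L_\infty$ is then perfectoid too, and \eqref{near} is solvable in $L_\infty$. If $w$ lies above a closed point, then the order of $y$ is divisible by $\ell$ in the value group of $L_\infty$, and the residue field is a perfectoid base. So \eqref{near} is again solvable. As \eqref{near} is an open condition on $w$ and $\Omega(L_\infty)$ is compact, finitely many $z$ suffice. This proves the claim.

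Iterate the claim so that every non-zero element of the union is eventually treated, and apply Corollary~\ref{hens}. The resulting field $(E,w)$ has $\ell$-divisible value group. If $w$ lies above a closed point we are done. Otherwise every unit of $E$ is an $\ell$-th power modulo a fixed $\varpi^\ell$ with $|\ell|\leq|\varpi|^\ell<1$. By successive approximation, Frobenius is surjective on $\Oo_E/\ell$, so the completion of $E$ is perfectoid.
\end{proof}

\subsection{Curves over PAC fields}

\begin{prop}\label{pac}
Let $k$ be a special PAC field and $L/k$ a function field in one variable. Let $Z^\circ$ be a dense open subset of a smooth projective geometrically connected curve $Z$ over $L$. There is a finite set $T$ of places of $L/k$ such that every $g\in L^\times$ which is an $\ell$-th power in $L_w^h$ for all $w\in T$ lies in $\Nm_1(Z^\circ/L)\cdot L^{\times\ell}$.
\end{prop}
\begin{proof}
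We may assume that $k$ is algebraically closed in $L$.

\medskip\noindent\textbf{Step 1.} Let $M/L$ be finite Galois, and let $\Sigma$ be a finite set of places of good reduction of $Z$. We claim that $Z^\circ$ has a closed point whose residue field $L'$ is separable of degree at least $5$, embeds in $L_w^h$ for all $w\in\Sigma$, and has its $L$-embeddings permuted $2$-transitively by the absolute Galois group of $M\bar k$.

In a general pencil of a complete linear system of large degree $\nu$ on $Z$, the general member is reduced and each non-reduced member has a single multiple point, of multiplicity two. The geometric monodromy group of the corresponding map $Z\to\mathbf P^1_L$ is transitive and generated by transpositions, so it is $S_\nu$. For $w\in\Sigma$ the residue field is PAC, so $Z(L_w^h)$ is infinite by Hensel's lemma. Hilbert's irreducibility theorem with weak approximation \cite[Lemma 3.4]{Gey} gives a fibre $\operatorname{Spec}L'\subseteq Z^\circ$ that has Galois group $S_\nu$ over $M$ and has an $L_w^h$-point for each $w\in\Sigma$. Over $M\bar k$ the Galois group is normal in $S_\nu$, with an $\ell$-group as quotient. It therefore contains $A_\nu$, which proves the claim.

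Apply the claim with $M=L$ and $\Sigma=\emptyset$ to get $L_1$. Let $T$ be a non-empty finite set containing the places of bad reduction of $Z$ and those ramified in $L_1$. Given $g$, we may multiply it by an $\ell$-th power and assume that it takes the value $1$ on $T$. Apply the claim again, with $M$ the Galois closure of $L_1$ and $\Sigma$ the support of $\dv(g)$, to get $L_2$.

Let $U$ be the complement of $T$ in the curve of $L$, and let $V_j$ be its normalization in $L_j$. Then $V_1\to U$ is \'etale, and $V_1$, $V_2$ and $V_{12}=V_1\times_UV_2$ are smooth geometrically connected curves.

\medskip\noindent\textbf{Step 2.} Write $H_1(V)$ for $H_1(V_{\bar k},\Z/\ell)$. We claim that
\begin{equation}\label{surj}
H_1(V_{12})\longrightarrow H_1(V_1)\times_{H_1(U)}H_1(V_2)
\end{equation}
is surjective.

First replace $U$ by a dense open $U'$ over which $V_2$ is \'etale. Let $\pi$ be its geometric fundamental group, $A_j$ a geometric fibre of $V_j$, and $I_j\subseteq\F_\ell[A_j]$ the augmentation submodule. The sequence
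\[
0\to I_1\otimes I_2\to\F_\ell[A_1\times A_2]\to\F_\ell[A_1]\oplus\F_\ell[A_2]\to\F_\ell\to0
\]
is exact. By Shapiro's lemma it suffices to show that $H_0(\pi,I_1\otimes I_2)=0$. The kernel $\pi'$ of the action on $A_1$ is $2$-transitive on $A_2$. So all differences of distinct elements of $A_2$ have the same class $x$ in $H_0(\pi',I_2)$. Three distinct elements give $x+x=x$. Hence $H_0(\pi',I_2)=0$, and the claim holds over $U'$.

An element of the target of \eqref{surj} lifts to a pair of classes over $U'$. Their images in $H_1(U')$ differ by loops around points of $U\setminus U'$. Since $V_1\to U$ is \'etale, these loops lift to loops that vanish in $H_1(V_1)$. Correcting the first class by them reduces us to the case already treated.

\medskip\noindent\textbf{Step 3.} For each of our affine curves $V$, let $J(V)$ be the generalized Jacobian with reduced modulus at infinity. It is a semiabelian variety. Its $k$-points are the divisors of degree zero on $V$, modulo divisors of functions equal to $1$ at infinity. Its geometric $\ell$-torsion is $H_1(V)$, compatibly with push-forward. So
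\[
\phi\colon J(V_{12})\longrightarrow G=J(V_1)\times_{J(U)}J(V_2)
\]
is surjective on geometric $\ell$-torsion.

Since $J(V_{12})(\bar k)$ is divisible, it follows that on $\bar k$-points the cokernel of $\phi$ has no $\ell$-torsion and the kernel is $\ell$-divisible. Thus the cokernel and the component group of the kernel are finite of order prime to $\ell$. For each $\xi\in G(k)$ there is therefore an $m$ prime to $\ell$ such that $\phi^{-1}(m\xi)_{\mathrm{red}}$ has a geometrically integral component. As $k$ is PAC, $m\xi\in\phi(J(V_{12})(k))$.

By the choice of $L_2$, the divisor of $g$ is the push-forward of a divisor $D$ on $V_2$. Take $\xi=(0,[D])$. We obtain a divisor on $V_{12}$ whose push-forwards are $\dv(b_1)$ on $V_1$ and $mD+\dv(b_2)$ on $V_2$, with $b_j\in L_j^\times$ equal to $1$ at infinity. The functions $\Nm_{L_1/L}(b_1)$ and $g^m\Nm_{L_2/L}(b_2)$ have the same divisor and take the value $1$ on $T$, so they are equal. Hence $g^m\in\Nm_1(Z^\circ/L)$.
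\end{proof}

\begin{cor}\label{paccor}
Let $\psi$ be a character of a function field $F$ in one variable over a special PAC field $k$. Either $\psi$ has a perfect PAC carrier, or there are a finite extension $L/F$, a place $w$ of $L/k$, and a character of $L_w^h$ all of whose carriers carry $\psi$.
\end{cor}
\begin{proof}
Assume that the second alternative fails. Let $L$ be a finite carrier and $Z^\circ$ as in Proposition~\ref{pac}. By that proposition and Lemma~\ref{local}, $\psi_L$ does not kill $\Nm_1(Z^\circ/L)$. So $Z^\circ$ has a point over a finite carrier containing $L$. Purely inseparable extensions of carriers are carriers. By countability we can thus build a perfect carrier over which every smooth geometrically connected curve has a point. Such a field is PAC \cite[Theorem 11.2.3]{FJ}.
\end{proof}

\section{Applications to Kato--Kuzumaki's conjecture}\label{appl}

\subsection{General transfer result}

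Let $\Hh_n$ be the class of countable fields that are the last term of an $\ell$-tower of weight at most $n$. It is closed under algebraic extensions, and it is empty for $n<0$.

\begin{lemma}\label{drop}
Let $K$ be a countable henselian field of rank one, with residue field $k\in\Hh_n$ and $\rho(K)\leq r$. Assume that $\rho(K)>0$, or that every character of $k$ has a carrier in $\Hh_{n-1}$. Then every character $\psi$ of $K$ has a carrier in $\Hh_{n+r-1}$.
\end{lemma}
\begin{proof}
If $\rho(K)>0$, choose $g$ with $\psi(g)\neq0$ and $v(g)\notin\ell\,vK$. The carrier $E$ of Lemma~\ref{formal}(3) has $\rho(E)\leq r-1$ by Lemma~\ref{rho}, so $E\in\Hh_{n+r-1}$.

If $\rho(K)=0$, then $K^\times/\ell=k^\times/\ell$ by Hensel's lemma, so $\psi$ induces a character of $k$. Let $k'\in\Hh_{n-1}$ be a carrier of the latter. Let $E/K$ be the unramified extension lifting the separable part of $k'/k$. Norms of units commute with reduction in unramified extensions, so $E$ carries $\psi$, and so does $E(\ell)$. The residue field of $E(\ell)$ is perfect, hence algebraic over $k'$, and $\rho(E(\ell))=0$. Thus $E(\ell)\in\Hh_{n-1}$.
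\end{proof}

\begin{prop}\label{one}
Let $K\in\Hh_n$ and let $F/K$ be a countable extension of transcendence degree $m<\infty$. Every character $\psi$ of $F$ has a carrier in $\Hh_{n+m-1}$.
\end{prop}
\begin{proof}
We argue by induction on the length of an $\ell$-tower ending with $K$, for all $F$ at once. If the last step has type (E), there is nothing to prove.

Choose $x$ with $\psi(x)\neq0$, transcendental over $K$ if $m\geq1$. By Lemma~\ref{formal}(2) it suffices to treat $K(x)$. So we may assume that $F/K$ is finite, or that $F=K(x)$ and $m=1$. In the second case, Lemma~\ref{formal}(1) allows us to replace $F$ by $K(\ell)(x)$, to which Section~\ref{char} applies.

\medskip\noindent\textbf{The base.} Suppose that $F$ is finite over a base of weight $1$, or that $K$ is algebraically closed and $m=1$. Then $F(\ell)$ is $C_1$ by Theorem~\ref{Aell}, so the algebraic closure of $F$ is a carrier. An algebraically closed field has no characters. For $m=1$ over a perfectoid base, Proposition~\ref{perfd} gives a carrier in $\Hh_1$. For $m=1$ over a finite or PAC field, Corollary~\ref{paccor} does so, using Lemma~\ref{drop} for $L_w^h$ in its second alternative.

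\medskip\noindent\textbf{A step (V) of weight $r$.} The residue field $k$ of $K$ lies in $\Hh_{n-r}$ and satisfies the proposition. If $F/K$ is finite, apply Lemma~\ref{drop} to $F$. If $m=1$, apply Proposition~\ref{tri} over $K(\ell)$. In case (a) there is nothing to prove.

In case (b), $\rho(L_w^h)\leq r$, and the residue field of $L_w^h$ has transcendence degree one over $k$. This residue field lies in $\Hh_{n-r+1}$, and by induction its characters have carriers in $\Hh_{n-r}$. Lemma~\ref{drop} gives a carrier in $\Hh_n$.

In case (c), either $w$ extends $v$, and then $\rho(E)\leq r$ and the residue field of $E$ is algebraic over $k$; or $w$ is trivial on $K$, and then $\rho(E)=0$ and the residue field is algebraic over $K$. In both cases $E\in\Hh_n$.
\end{proof}

\begin{thm}\label{carrier}
Every character $\psi$ of degree $q$ of a field $F\in\Hh_n$ has a carrier in $\Hh_{n-q}$.
\end{thm}
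\begin{proof}
We use induction on $q$, the case $q=0$ being trivial. Choose a symbol with $\psi(\{a_1,\dots,a_q\})=1$. By Proposition~\ref{one}, the character $b\mapsto\psi(\{b,a_2,\dots,a_q\})$ has a carrier $E\in\Hh_{n-1}$. Write $E$ as an increasing union of finite extensions $L_j/F$, $j\in\mathbf N$. By the projection formula there are $b_j\in L_j^\times$ with $\psi_{L_j}(\{b_j,a_2,\dots,a_q\})=1$.

Fix a non-principal ultrafilter on $\mathbf N$. For $\gamma\in\K_{q-1}(E)=\varinjlim\K_{q-1}(L_j)$, let $\psi'(\gamma)$ be the limit of $\psi_{L_j}(\{b_j,\gamma\})$ along it. Then $\psi'(\{a_2,\dots,a_q\})=1$, so $\psi'$ is a character of degree $q-1$ of $E$. By induction it has a carrier in $\Hh_{n-q}$.

It remains to see that a finite carrier $E'$ of $\psi'$ carries $\psi$. For some $j_0$ we have $E'=E\otimes_{L_{j_0}}L'$ with $L'/L_{j_0}$ finite, and there is $\gamma\in\K_{q-1}(L')$ with $\psi'(\Nm_{E'/E}\gamma)\neq0$. For $j\geq j_0$,
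\[
\psi_{L_jL'}(\{b_j,\gamma\})=\psi_{L_j}(\{b_j,\Nm_{L'/L_{j_0}}\gamma\}),
\]
and this is non-zero for infinitely many $j$. The fields $L_jL'$ exhaust $E'$.
\end{proof}

\subsection{Towers}

\begin{proof}[Proof of Theorem~\ref{B}]
A finite extension of $F$ is one more step of weight zero. So it suffices to consider a hypersurface $X\subseteq\mathbf P^{N-1}_F$ of degree $d$ with $N>d^i$. We first show that
\begin{equation}\label{goal}
\K_q(F)=\Nm_q(X/F)+\ell\,\K_q(F)
\end{equation}
whenever $F$ is the last term of an $\ell$-tower of weight at most $n$.

View the $\ell$-tower as a many-sorted structure, with its inclusions, valuations and residue maps, and with constants for transcendence bases. A countable elementary substructure is an $\ell$-tower of the same weight. We may choose it to contain the coefficients of $X$ and the entries of a given symbol. Norms from $X$ remain sums of norms from $X$ after extending the base field. So we may assume that $F\in\Hh_n$.

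If \eqref{goal} fails, some character $\psi$ of degree $q$ kills $\Nm_q(X/F)$. By Theorem~\ref{carrier} it has a carrier $E\in\Hh_{n-q}$; in particular $q\leq n$. The carrier $E(\ell)$ is $C_{n-q}$ by Theorem~\ref{Aell}, hence $C_i$. So $X$ has a point over a finite carrier $L$. But then $\psi_L=0$, which is absurd.

For $\ell\neq p$, the given tower is an $\ell$-tower of weight at most $n$. This proves the first assertion and case (1). In case (3), $F_j,\dots,F_m$ is a $p$-tower of weight at most $n$, so \eqref{goal} also holds for $\ell=p$. In case (2), $\K_q(F)$ is $p$-divisible for $q\geq1$. For $q=0$ we have $i\geq1$, so $\chi(X,\Oo_X)=1$, and Lemma~\ref{euler}(2) applies.
\end{proof}

\begin{proof}[Proof of the Corollary]
Sufficiency follows from Theorem~\ref{B}, since the perfection is a step of weight zero and $F$ is algebraically closed if $n=0$. If $F_0$ is finite and $F$ has characteristic $p$, then $[F:F^p]=p^{n-1}$. In that situation $C_1^{n-1}$ descends from the perfection to $F$ by \cite[Lemma 1.20]{GK}.

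For necessity we may assume that $i+q=n-1$. Let $\delta\in\{0,1\}$ be the weight of $F_0$, and fix $\ell\neq p$. By induction on the tower, $F$ has a valuation $w$ composed of $s=n-\delta$ excellent discrete valuations, whose residue field $k$ is finite over $F_0$. Choose $t_1,\dots,t_s$ whose values form a basis of $wF$. The iterated residue $\partial\colon\K_s(F)\to\Z$ is, up to sign, the determinant of the values of the entries. Put $j=s-q=i+1-\delta$, and let $\psi(\alpha)=\partial\{t_1,\dots,t_j,\alpha\}\bmod\ell$. This is a character of degree $q$.

If $\delta=0$, let $\nu(x)=x^\ell$. If $\delta=1$, let $\nu$ be a lift of the norm form of the extension of $k$ of degree $\ell$. The form
\[
\sum_{0\leq e_1,\dots,e_j<\ell}t_1^{e_1}\cdots t_j^{e_j}\,\nu(x_e)
\]
has degree $\ell$ and $\ell^{i+1}$ variables. Suppose that it has a non-trivial zero over a finite extension $L$, and let $w'$ extend $w$ to $L$. Either $\ell$ divides the residue degree $f_{w'}$, or $w'(t_1),\dots,w'(t_j)$ are linearly dependent in $w'L/\ell$; otherwise the non-zero terms of the sum would have distinct values. Since $\partial\circ\Nm_{L/F}=\sum_{w'}f_{w'}\partial_{w'}$ by \cite[Corollary 7.4.3]{GSz}, we get $\psi_L=0$. So $F$ is not $C_i^q$ away from $p$. By Lemma~\ref{formal}(1), neither is its perfection.
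\end{proof}

\subsection{Laurent series over a henselian field}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $K$ be the discretely valued field. Its finite extensions satisfy the same hypotheses, so we consider a hypersurface $X\subseteq\mathbf P^{N-1}_K$ of degree $d$ with $N>d^i$. Each instance of the $C_i^q$ property of $k$ is witnessed by finitely many elements. Taking the union of a chain of countable elementary substructures that contain such witnesses, we may assume that $K$ is countable. Fix a coefficient field $k\subseteq K$.

Suppose that, for some $\ell$, a character $\psi$ of degree $q+1$ kills $\Nm_{q+1}(X/K)$. The group $\K_{q+1}(K)/\ell$ is generated by the classes $\{\pi,\gamma\}$, where $\pi$ is a uniformizer and $\gamma\in\K_q(k)$. So, for some $\pi$, the map $\psi'(\gamma)=\psi(\{\pi,\gamma\})$ is a character of degree $q$ of $k$.

Since $k$ is $C_i^q$, every form of degree $e$ in more than $e^i$ variables over a finite carrier of $\psi'$ has a non-trivial zero over a larger finite carrier. By countability, $\psi'$ has a carrier $k'$ that is $C_i$. This field is henselian of characteristic zero, so it is stably $C_i$ by Fact~\ref{gk}(2). Hence the field $E$ generated over $Kk'$ by a compatible system of roots of $-\pi$ of all orders is $C_i$.

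For a finite subextension $l/k$ of $k'$ and $\gamma\in\K_q(l)$, the class $\{-(-\pi)^{1/m},\gamma\}$ over $Kl((-\pi)^{1/m})$ has norm $\{\pi,\Nm_{l/k}\gamma\}$. Thus $E$ carries $\psi$. This contradicts $X(E)\neq\emptyset$.
\end{proof}

\begin{thebibliography}{HHK09}
\small
\bibitem[Ber90]{Ber90} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.
\bibitem[Ber93]{Ber93} V. Berkovich, \'Etale cohomology for non-Archimedean analytic spaces, \emph{Publ. Math. IH\'ES} 78 (1993).
\bibitem[DW14]{DW} C. Demarche and D. Wei, Hasse principle and weak approximation for multinorm equations, \emph{Israel J. Math.} 202 (2014).
\bibitem[ELW15]{ELW} H. Esnault, M. Levine and O. Wittenberg, Index of varieties over Henselian fields and Euler characteristics of coherent sheaves, \emph{J. Algebraic Geom.} 24 (2015).
\bibitem[FJ08]{FJ} M. Fried and M. Jarden, \emph{Field arithmetic}, 3rd ed., Springer, 2008.
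\bibitem[Gam25]{Gam} F. Gambardella, Kato-Kuzumaki's properties for function fields over higher local fields, arXiv:2504.13100.
\bibitem[GK26]{GK} F. Gambardella and K. Kartas, Transfer principles and the Kato-Kuzumaki conjecture, arXiv:2603.01815.
\bibitem[GS25]{GS} F. Gambardella and H. C. Shaw, Stability of the Kato-Kuzumaki's properties under field extensions, arXiv:2511.05201.
\bibitem[Gey78]{Gey} W.-D. Geyer, Galois groups of intersections of local fields, \emph{Israel J. Math.} 30 (1978).
\bibitem[GSz17]{GSz} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, 2nd ed., Cambridge Univ. Press, 2017.
\bibitem[HHK09]{HHK} D. Harbater, J. Hartmann and D. Krashen, Applications of patching to quadratic forms and central simple algebras, \emph{Invent. Math.} 178 (2009).
\bibitem[Izq18]{Izq} D. Izquierdo, On a conjecture of Kato and Kuzumaki, \emph{Algebra Number Theory} 12 (2018).
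\bibitem[ILA22]{ILA} D. Izquierdo and G. Lucchini Arteche, On Kato and Kuzumaki's properties for the Milnor $K_2$ of function fields of $p$-adic curves, arXiv:2206.04214.
\bibitem[JK25]{JK} F. Jahnke and K. Kartas, Beyond the Fontaine--Wintenberger theorem, \emph{J. Amer. Math. Soc.} 38 (2025).
\bibitem[Kar]{Kar} K. Kartas, Perfectoid $C_i$ transfer, preprint.
\bibitem[KK86]{KK} K. Kato and T. Kuzumaki, The dimension of fields and algebraic $K$-theory, \emph{J. Number Theory} 24 (1986).
\bibitem[KL15]{KL} K. Kedlaya and R. Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque 371, 2015.
\bibitem[Kuh16]{Kuh} F.-V. Kuhlmann, The algebra and model theory of tame valued fields, \emph{J. reine angew. Math.} 719 (2016).
\bibitem[Lan52]{Lang} S. Lang, On quasi algebraic closure, \emph{Ann. of Math.} 55 (1952).
\bibitem[Meh19]{Meh} V. Mehmeti, Patching over Berkovich curves and quadratic forms, \emph{Compos. Math.} 155 (2019).
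\bibitem[MB12]{MB} L. Moret-Bailly, An extension of Greenberg's theorem to general valuation rings, \emph{Manuscripta Math.} 139 (2012).
\bibitem[Nag57]{Nag} M. Nagata, Note on a paper of Lang concerning quasi algebraic closure, \emph{Mem. Coll. Sci. Univ. Kyoto} 30 (1957).
\bibitem[RZ60]{RZ} A. Robinson and E. Zakon, Elementary properties of ordered abelian groups, \emph{Trans. Amer. Math. Soc.} 96 (1960).
\bibitem[Sch12]{Sch} P. Scholze, Perfectoid spaces, \emph{Publ. Math. IH\'ES} 116 (2012).
\bibitem[Wit15]{Wit} O. Wittenberg, Sur une conjecture de Kato et Kuzumaki concernant les hypersurfaces de Fano, \emph{Duke Math. J.} 164 (2015).
\end{thebibliography}

\end{document}
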